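\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{Progressions in quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
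We prove that progressions $x,xg,\ldots,xg^k$ of any fixed length mix in $\SL_d(q)$, for $d$ fixed and $q\to\infty$. This was known for three terms, and for four terms when $d=2$ and $g$ is diagonalizable. More generally, we obtain mixing in every quasirandom group whose simple quotients are linear or symplectic. In an arbitrary quasirandom group $G$ we obtain it for a positive proportion of the ratios $g$. In particular, any $k+1$ dense subsets of $G$ are joined by $\gg|G|^2$ progressions.
\end{abstract}

\maketitle

\section{Introduction}

In a Cayley graph with a large spectral gap, the edges $(x,xg)$ are spread evenly between any two large sets of vertices. Gowers \cite{Gow08} showed that, when $g$ is a typical element, this behaviour is forced by the absence of small representations. The strong form of his condition, which drives the theorem of Bourgain and Gamburd \cite{BG08}, is the following.

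\begin{definition}
For $\varepsilon>0$, we call a finite group $G$ \emph{$\varepsilon$-quasirandom} if the trivial character is its only irreducible character of degree less than $|G|^\varepsilon$.
\end{definition}

Sabatini \cite{Sab26} recently asked how much of expansion follows from this property alone, and showed that the spectral gap of such a group is governed by its simple quotients. We take up his question for higher-order mixing, where an edge is replaced by a progression. Given $f_0,\ldots,f_k\colon G\to[-1,1]$ and $g\in G$, put
$$ D(g) \>:=\> \Big|\, \E_{x\in G}\prod_{j=0}^k f_j(xg^j)-\prod_{j=0}^k \E f_j \,\Big| . $$
We say that progressions of length $k+1$ \emph{mix} if $\E_g D(g)=o(1)$ as $|G|\to\infty$, uniformly in the functions.

For $k=1$ this is the result of Gowers, who asked about $k=2$. Tao \cite{Tao13} answered him for $\SL_d(q)$, Peluse \cite{Pel18} for the finite simple groups, and Bhangale--Harsha--Roy \cite{BHR22} for all quasirandom groups. Tao also raised the problem of longer progressions. He obtained a partial result for $k=3$ in $\SL_2(q)$, with $g$ restricted to the elements that are diagonalizable over $\F_q$. As far as we know, nothing more has been proved for $k\geq3$. (See \cite{BT14} for a different pattern.) Our first result covers all lengths.

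\begin{theorem}\label{thMain}
Fix $\varepsilon>0$ and $k\geq1$. If $G$ is $\varepsilon$-quasirandom and each simple quotient of $G$ has the form $\PSL_d(q)$ or $\PSp_{2d}(q)$, then $\E_{g\in G}D(g)=o(1)$.
In particular, progressions of every length mix in $\SL_d(q)$, for $d$ fixed and $q\to\infty$.
\end{theorem}

With no hypothesis on the simple quotients, we lose only a constant proportion of the ratios.

\begin{theorem}\label{thAll}
There is $c(\varepsilon)>0$ such that every large $\varepsilon$-quasirandom group $G$ has a normal subset $\cS$, of size at least $c(\varepsilon)|G|$, with $\E_{g\in\cS}D(g)=o(1)$ for each fixed $k$.
\end{theorem}

Taking indicator functions gives a Szemer\'edi theorem for unrelated sets, which is false in large abelian groups.

\begin{corollary}
Let $G$ be $\varepsilon$-quasirandom and let $A_0,\ldots,A_k\subseteq G$ have densities $\alpha_0,\ldots,\alpha_k$. Then at least $(c(\varepsilon)\alpha_0\cdots\alpha_k-o(1))|G|^2$ pairs $(x,g)$ satisfy $xg^j\in A_j$ for all $j$.
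\end{corollary}

We now describe the proof. An obstruction to mixing is a function that looks like a nilsequence along many cosets of the conjugates of an abelian subgroup $T$. If $T$ normalizes a unipotent subgroup, one can work in a group of type $ax+b$, as Tao does for $k=3$. Our substitute for his argument is Proposition~\ref{propCore}, which holds for all $k$. It combines the degree lowering method of Peluse and Prendiville \cite{Pel19,PP24} with an argument using valuations.

An anisotropic torus normalizes no such subgroup, and here we need two further ideas. The map $(t_1,t_2)\mapsto xt_1ht_2z$ sends every horizontal and every vertical line of $T\times T$ to a coset of a conjugate of $T$. The concatenation theorem of Tao and Ziegler \cite{TZ16} therefore moves the obstruction to the curves $t\mapsto x\,tht^{-1}z$, where $h$ may be taken in a small conjugacy class (Lemma~\ref{lemComm}). If $h$ is a transvection, then a conjugate $LhL^{-1}$ is determined, up to a scaling, by the restriction of $L$ to a hyperplane. This lets us use the \emph{additive} structure of the matrices $L$, and Proposition~\ref{propCore} applies again. Finally, we pass from simple groups to quasirandom groups along the normal series used in \cite{Sab26}.

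Our bounds are qualitative. For unitary, orthogonal and exceptional quotients we do not obtain mixing for almost all $g$. We also make no progress on the uniform expansion conjecture of \cite{Sab26}; see \cite{BB26} for the state of that problem.

Section~\ref{secPre} collects the tools. Proposition~\ref{propCore} is proved in Section~\ref{secCore} and applied in Section~\ref{secUni}. The two theorems are deduced in Section~\ref{secEnd}.

\vspace{0.1cm}\noindent{\bfseries Notation.}
We write $t^z=z^{-1}tz$. Averages are uniform and independent unless otherwise stated. A \emph{pattern} is a fixed list $a_0,\ldots,a_k$ of distinct integers. For a probability measure $\nu$ on a group $H$, we denote by $\|\nu\|_H$ the norm of convolution by $\nu$ on the functions of mean zero.

\section{Preliminaries}\label{secPre}

\subsection{Limits}
We argue by contradiction, starting from a sequence of counterexamples. So every group, function, etc.\ stands for a sequence, and the words $o(1)$, \emph{bounded} and \emph{unbounded} refer to a fixed nonprincipal ultrafilter. An estimate that holds for all sequences is automatically uniform, since we can apply it to the worst case. An ultraproduct of finite probability spaces carries its Loeb measure. Up to null sets, its bounded measurable functions are the limits of bounded sequences of functions.

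\subsection{Quasirandom groups}
Let $G$ be $\varepsilon$-quasirandom, with $|G|$ unbounded. We use the following facts from \cite{BS25} and \cite[Section~2.1 and the proof of Lemma~3.2]{Sab26}.
\begin{itemize}
\item[(Q1)] Nontrivial quotients of $G$ are $\varepsilon$-quasirandom of order at least $|G|^\varepsilon$, and $G$ acts trivially on every set of size at most $|G|^\varepsilon$.
\item[(Q2)] $G/\Sol(G)$ is a product of boundedly many simple groups of Lie type of bounded rank.
\item[(Q3)] One can reach the trivial group from $G$ in a bounded number of steps, each of which factors out the center, a non-central abelian minimal normal subgroup, or a simple direct factor.
\end{itemize}
If $H$ is quasisimple of Lie type over $\F_q$, Gluck \cite{Glu95} proved that $|\chi(h)|\ll q^{-1/2}\chi(1)$ for every nontrivial irreducible $\chi$ and every non-central $h$. Thus, for $q$ unbounded,
\begin{equation}\label{eqGluck}
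\|\nu\|_H=o(1)\quad\text{if $\nu$ is conjugation-invariant and $\nu(Z(H))=o(1)$.}
\end{equation}

\begin{lemma}\label{lemChief}
Let $V$ be a non-central minimal normal subgroup of $G$ which is an abelian $p$-group, and let $\F$ be the field $\End_G(V)$. Then:
\begin{itemize}
\item[(i)] the simple quotients of $G/C_G(V)$ are of Lie type in characteristic $p$;
\item[(ii)] $n=\dim_\F V$ is bounded;
\item[(iii)] $\Prob_{z\in G}(u^z\in V')=o(1)$ for each nonzero $u\in V$ and proper $\F$-subspace $V'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $L=G/C_G(V)$ and $Z=Z(L)$. The module $\overline V=V\otimes_\F\overline\F$ is irreducible, and $n\leq\log_2|G|$. By (Q1) and Clifford's theorem, each normal subgroup of $L$ acts homogeneously on $\overline V$. So abelian normal subgroups consist of scalars.

Suppose that $B/Z$ is an abelian minimal normal subgroup of $L/Z$. Then $Z(B)=Z$. Representatives of the cosets of $Z$ in $B$ are eigenvectors, with distinct characters, for the conjugation action of $B$ on $\End(\overline V)$. Hence $|B/Z|\leq n^2$, and $B/Z$ is central by (Q1). This contradicts Gr\"un's lemma \cite[Lemma~2.11]{Sab26}.

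So $L/Z$ is a product of simple groups, by (Q2). Take one of them, say over $\F_q$; then $\log q\gg\log|G|$. The corresponding quasisimple normal subgroup of $L$ acts on $\overline V$ as a multiple of a nontrivial irreducible module $V_1$. In cross characteristic we would have $\log n\gg\log q$ by \cite{LS74}. This proves (i).

Write $q=p^e$ and $|\F|=p^f$. The module $V_1$ is invariant under $\mathrm{Gal}(\overline\F/\F)$. In its Steinberg tensor decomposition, the set of positions $i\in\mathbb Z/e\mathbb Z$ with a nontrivial factor is therefore invariant under translation by $f$ (see \cite[Section~5.4]{KL90}). Thus $n\geq2^{e/f}$ and $|G|\geq p^{fn}\geq q^{n/\log_2n}$, which gives (ii).

If (iii) fails, choose a counterexample $V'$ of least dimension. The translates of $V'$ under $G$ all have the same probability, while the intersection of two of them has probability $o(1)$. So there are boundedly many translates, and $V'$ is invariant by (Q1). This is impossible.
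\end{proof}

\subsection{Box norms}
Let $W$ be a finite abelian group, and let all functions in this subsection be bounded by $1$. Put $\Delta_hF(\beta)=F(\beta+h)\overline{F(\beta)}$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ for $h\in W^s$. For subgroups $K_1,\ldots,K_s$, the box norm is defined by
$$\|F\|_{K_1,\ldots,K_s}^{2^s}=\E_{h\in K_1\times\cdots\times K_s}\E_\beta\,\Delta_hF(\beta).$$
When every $K_i$ equals $W$, this is the Gowers norm $\|F\|_{U^s}$.

For two tuples $h^0,h^1$ and $\omega\in\{0,1\}^s$, write $h^\omega=(h_i^{\omega_i})_i$, and let $\mathcal C$ denote complex conjugation. If $b_i(h)$ does not depend on $h_i$, then Cauchy--Schwarz gives
\begin{equation}\label{eqCS}
\Big|\E_h\,\Phi(h)\prod_{i=1}^sb_i(h)\Big|^{2^s}\leq\E_{h^0,h^1}\prod_\omega\mathcal C^{|\omega|}\Phi(h^\omega).
\end{equation}
In particular,
\begin{equation}\label{eqBox}
|\E_\beta\,FF_1\cdots F_s|\leq\|F\|_{K_1,\ldots,K_s}\quad\text{if each $F_i$ is $K_i$-invariant.}
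\end{equation}
The next result is the qualitative Bessel inequality for box norms from \cite{TZ16}, stated for subgroups.

\begin{theorem}[Tao--Ziegler]\label{thBessel}
Fix $s$, and let $K_{i,1},\ldots,K_{i,s}$ be subgroups of $W$, for $i$ in a finite set. If $\E_{i,i'}\|F\|_{(K_{i,j}+K_{i',j'})_{j,j'\leq s}}=o(1)$, then $\E_i\|F\|_{K_{i,1},\ldots,K_{i,s}}=o(1)$.
\end{theorem}

We also need the two standard inequalities behind degree lowering \cite{PP24}.

\begin{lemma}\label{lemLower}
Let $r\geq0$, and let $\xi_h$ be a character of $W$ for each $h\in W^r$.
\begin{itemize}
\item[(i)] Let $F=\E_zF_z$ and $\cH\subseteq W^r$, and put $\xi_{h^0,h^1}=\prod_\omega\mathcal C^{|\omega|}\xi_{h^\omega}$. Then
$$\big(\E_h1_\cH(h)\,|\E_\beta\,\Delta_hF\cdot\xi_h|\big)^{2^r}\leq\E_{h^0,h^1}\,|\E_{z,\beta}\,\Delta_{h^0-h^1}F_z\cdot\xi_{h^0,h^1}|\prod_\omega1_\cH(h^\omega).$$
\item[(ii)] If $\xi_h=\prod_{i=1}^r\xi_h^{(i)}$, where the character $\xi_h^{(i)}$ does not depend on $h_i$, then $\E_h|\E_\beta\,\Delta_hF\cdot\xi_h|^2\leq\|F\|_{U^{r+1}}$.
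\end{itemize}
\end{lemma}
\begin{proof}
For (i), replace the absolute values by coefficients $u_h$ of modulus $1_\cH(h)$. In $\Delta_hF(\beta)$, expand the factor $F(\beta+\sum h_i)$ as an average over $z$. Every other factor omits some $h_i$. For fixed $\beta$ and $z$, apply \eqref{eqCS} with $\Phi(h)=u_h\xi_h(\beta)F_z(\beta+\sum h_i)$. Then average over $\beta$ and $z$, and translate $\beta$.

For (ii), the left side equals $\E_{\beta,h,h'}\,\Delta_{h'}\Delta_hF(\beta)\,\xi_h(h')$. Apply \eqref{eqCS} in the variables $h_1,\ldots,h_r,h'$, with $\Phi=F(\beta+h'+\sum h_i)$.
\end{proof}

\subsection{Host--Kra factors}
Let $\sigma$ be an invertible measure-preserving transformation of a probability space, not necessarily ergodic. The Host--Kra seminorms \cite{HK05} of a bounded real function are given by
\begin{equation}\label{eqHK}
\|F\|_s^{2^s}=\lim_{N\to\infty}\E_{n\in[N]^s}\int\prod_{\omega\in\{0,1\}^s}F\circ\sigma^{\omega\cdot n}.
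\end{equation}
If all the seminorms of one of $F_0,\ldots,F_k$ vanish, then for every pattern
\begin{equation}\label{eqChar}
\lim_{N\to\infty}\E_{n\leq N}\int\prod_jF_j\circ\sigma^{a_jn}=0.
\end{equation}
There is a factor $\cZ_s(\sigma)=\cZ_s(\sigma^{-1})$ such that $\|F\|_{s+1}=0$ if and only if $\E(F\,|\,\cZ_s(\sigma))=0$. This conditional expectation commutes with pullback along factor maps. These facts apply to Loeb spaces, because we can always pass to a countably generated factor.

\begin{theorem}[Tao--Ziegler]\label{thConcat}
Let $\sigma_1,\sigma_2$ be commuting transformations, and let $P_i$ be the conditional expectation onto $\cZ_s(\sigma_i)$. If all the seminorms of $F$ for $\sigma_1\sigma_2$ vanish, then $\langle P_1F,P_2F\rangle=0$.
\end{theorem}
\begin{proof}
The factor $\cZ_s(\sigma_1)$ is $\sigma_2$-invariant, so $P_2$ preserves the range of $P_1$. Thus $P_1P_2$ is the projection onto $\cZ_s(\sigma_1)\wedge\cZ_s(\sigma_2)$. By the concatenation theorem for characteristic factors \cite{TZ16}, this is contained in the factor $\cZ_{2s}$ of the $\mathbb Z^2$-action. Passing to a subgroup can only increase the seminorms, so the latter factor is contained in $\cZ_{2s}(\sigma_1\sigma_2)$. Hence $P_1P_2F=0$.
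\end{proof}

\section{Invariance along a moving subspace}\label{secCore}

In this section $T$ is a finite abelian group, acting linearly on a vector space $W$ of bounded dimension over a finite field $\F$, and $K$ is a subspace of $W$. We assume the following.
\begin{itemize}
\item[(H1)] $W\otimes\overline\F$ is the direct sum of the eigenspaces of distinct characters $\chi_1,\ldots,\chi_m$ of $T$, and $\chi_i/\chi_j$ has unbounded order for $i\neq j$.
\item[(H2)] The subspaces $yK$, for $y\in T$, span $W$.
\end{itemize}
For $\kappa\in K$, let $\kappa_1,\ldots,\kappa_m$ be its components in the eigenspaces. By (H2), all these components together span $W\otimes\overline\F$.

A function $f\colon T\times W\to\mathbb C$ is \emph{admissible} if $|f|\leq1$ and $f(y,\cdot)$ is $yK$-invariant for every $y$. We write $\bar{\mathrm E}f(y)=\E_\beta f(y,\beta)$. Given a pattern, let
$$\Lambda(f_0,\ldots,f_k)\>:=\>\E_{y,t\in T}\,\E_{\beta\in W}\prod_{j=0}^kf_j(yt^{a_j},\beta).$$

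\begin{proposition}\label{propCore}
If $f_0,\ldots,f_k$ are admissible, then
$$\Lambda(f_0,\ldots,f_k)=\Lambda(\bar{\mathrm E}f_0,\ldots,\bar{\mathrm E}f_k)+o(1).$$
\end{proposition}

We begin with some consequences of the hypotheses. Let $\mathbb L$ be the ultraproduct of the fields $\overline\F$.

\begin{lemma}\label{lemGeneric}
\begin{itemize}
\item[(i)] Let $\psi_1,\ldots,\psi_r\colon T\to\overline\F^\times$ be boundedly many characters whose pairwise ratios have unbounded order. Then a nontrivial linear combination of them vanishes with probability $o(1)$.
\item[(ii)] For fixed nonzero integers $b_i$ and random $t_i\in T$, we have $\sum_{i=1}^mt_i^{b_i}K=W$ with probability $1-o(1)$.
\item[(iii)] For almost every $t$ there is a valuation on $\mathbb L$, trivial on the prime field, taking distinct values at $\chi_1(t),\ldots,\chi_m(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We use induction on $r$, the case $r=1$ being clear. Let $X$ be the zero set of $\sum c_i\psi_i$, where all $c_i\neq0$. For almost all $s\in T$ the values $\psi_i(s)$ are distinct. The set $X\cap Xs^{-1}$ then has density $o(1)$, because the shorter combination $\sum c_i(\psi_i(s)-\psi_1(s))\psi_i$ vanishes on it. The average of this density over $s$ is the square of the density of $X$.

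(ii) Apply (i) to one row at a time to see that the matrix $(\chi_j(t_i)^{b_i})$ is invertible with probability $1-o(1)$. In that case $\sum t_i^{b_i}K\otimes\overline\F$ contains every $\kappa_j$.

(iii) In the ultraproduct, choose a basis $\psi_1,\ldots,\psi_r$, modulo torsion, of the group generated by the $\chi_i$. By (i), applied to monomials, the $\psi_i(t)$ are almost surely algebraically independent over the prime field. Take the monomial valuation that gives them rationally independent values, and extend it to $\mathbb L$. Each $\chi_i(t)/\chi_j(t)$ with $i\neq j$ is a root of unity times a nontrivial monomial, so it has nonzero value.
\end{proof}

The next lemma is finitary. Its implied constants depend only on $\delta$ and the pattern.

\begin{lemma}\label{lemDim}
Let $\phi_0,\ldots,\phi_k$ be functions from $\mathbb Z$ to a vector space, and fix $l$. Suppose that $R$ is large and that
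$$\sum_j\phi_j(b+a_jc)=0$$
for all $(b,c)$ in a set $\Gamma\subseteq[R]^2$ of size at least $\delta R^2$. Then $M_0=\{b+a_lc:(b,c)\in\Gamma\}$ has a subset $M$, with $|M|\gg R$, such that $\phi_l(M)$ spans a space of dimension $O(\log^kR)$.
\end{lemma}
\begin{proof}
We use induction on $k$. For $k=0$ take $M=M_0$. Otherwise choose $j\neq l$, and let $\Gamma_h$ be the set of $(b,c)\in\Gamma$ with $(b-a_jh,c+h)\in\Gamma$. By Cauchy--Schwarz, $|\Gamma_h|\gg R^2$ for $\gg R$ nonzero values of $h$, all with $|h|<R$. On $\Gamma_h$ we can subtract the two relations, which removes $\phi_j$. Put $e=a_l-a_j$. By induction there are a set $M_h\subseteq M_0$ of size $\gg R$ and a subspace $A_h$ of dimension $O(\log^{k-1}R)$ such that
$$n+eh\in M_0\quad\text{and}\quad\phi_l(n+eh)-\phi_l(n)\in A_h\qquad(n\in M_h).$$
Join $n$ to $n+eh$ by an edge with label $h$. This graph has $O(R)$ vertices and $\gg R^2$ edges, so it has a subgraph of minimum degree at least $\gamma R$, with $\gamma\gg1$. Each label occurs at most twice at a vertex.

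Given a subspace $A$, partition the vertices of the subgraph according to the value of $\phi_l$ modulo $A$. Suppose that all classes have size less than $\gamma R/2$. Then the edges leaving any given class carry at least $\gamma R/4$ labels. So some label $h$ leaves a proportion at least $\gamma/8$ of the classes. Replacing $A$ by $A+A_h$ multiplies the number of classes by at most $1-\gamma/16$. Starting from $A=0$, after $O(\log R)$ such steps some class $M$ has size at least $\gamma R/2$. The span of $\phi_l(M)$ has dimension at most $\dim A+1$.
\end{proof}

\begin{lemma}\label{lemPhase}
For $0\leq j\leq k$ and $y\in T$, let $\xi_{j,y}$ be a linear form on $W$ that vanishes on $yK$. Then, for each $l$,
$$\Prob_{y,t}\Big(\sum_j\xi_{j,\,yt^{a_j}}=0\ \text{ and }\ \xi_{l,\,yt^{a_l}}\neq0\Big)=o(1).$$
\end{lemma}
\begin{proof}
Suppose not. For $\kappa\in K$ put $\eta_j(y)=(\xi_{j,y}(\kappa_i))_{i\leq m}$. We can choose $\kappa$, from a basis of $K$, so that the set $\mathcal G$ of pairs $(y,t)$ with
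$$\sum_j\eta_j(yt^{a_j})=0\quad\text{and}\quad\eta_l(yt^{a_l})\neq0$$
has Loeb measure $2\delta>0$. Since $\xi_{l,y}(y\kappa)=0$, for all $y$ we have
\begin{equation}\label{eqRel}
\sum_i\chi_i(y)\,\eta_l(y)_i=0.
\end{equation}

Fix a large integer $R$. For random $y,t,s\in T$, each pair $(ys^b,ts^c)$ is uniform. So we can choose $y,t,s$ such that $(ys^b,ts^c)\in\mathcal G$ for at least $\delta R^2$ pairs $(b,c)\in[R]^2$, and such that $s$ admits a valuation $v$ as in Lemma~\ref{lemGeneric}(iii).

Apply Lemma~\ref{lemDim} to $\phi_j(n)=\eta_j(yt^{a_j}s^n)$, regarding $\mathbb L^m$ as a vector space over the prime field. We obtain a set $M$ of $\gg R$ integers on which $\phi_l$ is nonzero, and on which the coordinates of $\phi_l$ lie in a subspace of $\mathbb L$ of dimension $B=O(\log^kR)$. The nonzero elements of this subspace have at most $B$ distinct valuations.

For $n\in M$, equation \eqref{eqRel} reads
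$$\sum_i\chi_i(yt^{a_l})\,\chi_i(s)^n\,\phi_l(n)_i=0 .$$
Two nonzero terms, say those of index $i\neq i'$, must have the same valuation. As $v(\chi_i(s))\neq v(\chi_{i'}(s))$, the integer $n$ is determined by $i$, $i'$ and the valuations of $\phi_l(n)_i$ and $\phi_l(n)_{i'}$. Thus $|M|\leq m^2B^2$, which is false for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propCore}]
We may assume that $k\geq1$. A \emph{phase} is an admissible function of the form $u(y)\xi_y(\beta)$, where each $\xi_y$ is a character of $W$ that is trivial on $yK$. We prove the following by induction on $l$, for $0\leq l\leq k+1$.
\begin{itemize}
\item[$(*_l)$] If $f_j$ is a phase for all $j\geq l$, and $\bar{\mathrm E}f_i=0$ for some $i$, then $\Lambda(f_0,\ldots,f_k)=o(1)$.
\end{itemize}
The proposition follows from $(*_{k+1})$ by multilinearity. Characters of $W$ correspond to linear forms, through the trace, so $(*_0)$ follows from Lemma~\ref{lemPhase}.

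Assume $(*_l)$, and suppose that $f_j$ is a phase for $j>l$. It is enough to treat the case $i\neq l$. Indeed, that case allows us to replace each $f_j$ with $j\neq l$ by $\bar{\mathrm E}f_j$, and after this the average is zero if $\bar{\mathrm E}f_l=0$. So let $i\neq l$, and suppose that $\Lambda(f_0,\ldots,f_k)\neq o(1)$. The function
$$F(y,\beta)=\E_{t\in T,\,\kappa\in K}\prod_{j\neq l}f_j(yt^{a_j-a_l},\beta+y\kappa)$$
is admissible. Replacing $f_l$ by any admissible $\phi$ gives the value $\E_{y,\beta}\,\phi F$ to $\Lambda$. By Cauchy--Schwarz this is not $o(1)$ for $\phi=\overline F$, and so \eqref{eqBox} gives
$$\E_{y,t}\,\|F(y,\cdot)\|_{(yt^{a_j-a_l}K)_{j\neq l}}\neq o(1).$$
Apply Theorem~\ref{thBessel} repeatedly, until every subgroup in the box norm is a sum of at least $m$ subspaces $yt_\mu^{b_\mu}K$ with independent $t_\mu$. By Lemma~\ref{lemGeneric}(ii) these sums are almost always equal to $W$. Hence there is a fixed $s$ with
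$$\E_y\|F(y,\cdot)\|_{U^s}\neq o(1),$$
and we take the least one. If $s=1$, a suitable $\phi$ depending only on $y$ contradicts $(*_l)$. So $s=r+2$ with $r\geq0$.

By the inverse theorem for the $U^2$ norm, there are a set $\cH\subseteq T\times W^r$ of density $\gg1$ and characters $\xi_{y,h}$ with
$$|\E_\beta\,\Delta_hF(y,\beta)\,\xi_{y,h}(\beta)|\gg1\qquad((y,h)\in\cH).$$
These characters are trivial on $yK$. Outside $\cH$ put $\xi_{y,h}=1$. Apply Lemma~\ref{lemLower}(i) for each $y$, with $z=(t,\kappa)$, and remove $\kappa$ by translating $\beta$. We obtain
\begin{equation}\label{eqSwap}
\E_{h^0,h^1}\E_y\,\Big|\E_{t,\beta}\,\xi_{y,h^0,h^1}(\beta)\prod_{j\neq l}\Delta_{h^0-h^1}f_j(yt^{a_j-a_l},\beta)\Big|\prod_\omega1_\cH(y,h^\omega)\>\gg\>1.
\end{equation}
Fix $h^0$ and $h^1$, and consider the contribution of those $y$ with $\xi_{y,h^0,h^1}\neq1$. It is a value of $\Lambda$ in which the functions of index at least $l$ are phases, and the one of index $l$ is annihilated by $\bar{\mathrm E}$. By $(*_l)$, this contribution is $o(1)$.

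Therefore a positive proportion of the triples $(y,h^0,h^1)$ satisfy $(y,h^0)\in\cH$ and $\xi_{y,h^0,h^1}=1$. For a positive proportion of the $y$, we can fix $h^1$ so that this holds for a positive proportion of the $h^0$. For these $h^0$, the character $\xi_{y,h^0}$ is a product of the characters $\xi_{y,h^\omega}^{\pm1}$ with $\omega\neq0$. Each of them omits some coordinate of $h^0$. Lemma~\ref{lemLower}(ii) now gives $\|F(y,\cdot)\|_{U^{r+1}}\gg1$, against the minimality of $s$.
\end{proof}

\section{Uniformity along an abelian subgroup}\label{secUni}

Let $G$ be any finite group and $T$ an abelian subgroup. Let $Y$ be the Loeb space of pairs $(w,g)\in G\times G$, where $w$ is uniform and $g=t^z$ for random $t\in T$ and $z\in G$. It carries the measure-preserving map $\rho(w,g)=(wg,g)$.

We say that a bounded real function $f$ on $G$ is \emph{$T$-uniform} if all the Host--Kra seminorms of $(w,g)\mapsto f(w)$ vanish. The $T$-uniform functions form a vector space, and the notion is compatible with pullback from a quotient of $G$. Below, $x$ and $z$ range over $G$, and $t$ ranges over $T$.

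\begin{lemma}\label{lemUni}
\begin{itemize}
\item[(i)] If $\E_{x,z,t}\prod_jf(xt^{a_j}z)=o(1)$ for every pattern, then $f$ is $T$-uniform.
\item[(ii)] If one of the bounded functions $f_0,\ldots,f_k$ is $T$-uniform and $c\in C_G(T)$, then $\E_{x,z,t}\prod_jf_j(x(ct)^{a_j}z)=o(1)$ for every pattern.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) holds because the integers $\omega\cdot n$ in \eqref{eqHK} are distinct for almost all $n$.

For (ii), let $\sigma(x,z,t,s)=(xs,z,t,s)$ on $G^2\times T^2$, and put $F_j=f_j(x(ct)^{a_j}z)$. Since $ts^n$ is uniform, the average in question equals $\int\prod F_j\circ\sigma^{a_jn}$ for every $n$. The map $(x,z,t,s)\mapsto(x(ct)^{a_j}z,s^z)$ is a factor map onto $Y$, so $F_j$ has the same seminorms as $f_j$. Now use \eqref{eqChar}.
\end{proof}

The next lemma replaces translation by conjugation, on a set that we are largely free to choose.

\begin{lemma}[Conjugation trick]\label{lemComm}
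Let $\nu$ be a probability measure on a subgroup $H\leqslant G$, with $\|\nu\|_H=o(1)$. Suppose that, for every pattern,
\begin{equation}\label{eqConj}
\E_{x,z,t}\,\E_{h\sim\nu}\prod_jf(x\,t^{a_j}ht^{-a_j}z)=o(1).
\end{equation}
Then $f$ is $T$-uniform.
\end{lemma}
\begin{proof}
On the space of quadruples $(x,h,z,t)$, consider the commuting maps
$$\sigma_1\colon x\mapsto xt,\qquad\sigma_2\colon z\mapsto t^{-1}z,$$
and the function $F=f(xhz)$. By \eqref{eqConj} and \eqref{eqHK}, all the seminorms of $F$ for $\sigma_1\sigma_2$ vanish.

Fix $s$, and let $\phi=\E(f\,|\,\cZ_s(\rho))$ on $Y$. Put $w=xhz$. The map $(x,h,z,t)\mapsto(w,t^{hz})$ intertwines $\sigma_1$ with $\rho$, and the map $(x,h,z,t)\mapsto(w,t^z)$ intertwines $\sigma_2$ with $\rho^{-1}$. Both preserve measure. So Theorem~\ref{thConcat} gives
$$\E\,\phi(w,t^{hz})\,\phi(w,t^z)=o(1),$$
where we represent $\phi$ by a bounded sequence of functions. The variables $w,h,z,t$ are independent. For fixed $w$ and $t$, apply the bound on $\|\nu\|_H$ to the function $z\mapsto\phi(w,t^z)$ on each coset $Hz$. We get
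$$\E_{w,t,z}\,\big|\E_{h\in H}\,\phi(w,t^{hz})\big|^2=o(1).$$
Therefore
$$\|\phi\|_2^2=\langle f,\phi\rangle=\E_{w,t,z}\,f(w)\,\E_{h\in H}\,\phi(w,t^{hz})$$
vanishes in the limit. This holds for every $s$.
\end{proof}

We say that a subgroup $H\leqslant G$ normalized by $T$ is \emph{$T$-regular} in each of the following two cases.
\begin{itemize}
\item[(a)] $H$ is the additive group of a finite field $\F$, and $T$ acts on it through a character $\lambda\colon T\to\F^\times$ of unbounded order.
\item[(b)] $H$ is a central quotient of $\SL_d(q)$, with $d\geq2$ bounded. The automorphisms induced by $T$ are those induced by a subgroup $\widetilde T$ of a maximal torus of $\SL_d(q)$, and the ratio of any two of the $d$ eigenvalues is a character of $\widetilde T$ of unbounded order.
\end{itemize}
We call $\lambda$, or these ratios, the \emph{roots} of $H$. In both cases they can be regarded as characters of $T$.

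\begin{proposition}\label{propReg}
Let $H$ be $T$-regular and let $f\colon G\to[-1,1]$. If
\begin{equation}\label{eqAvg}
\E_{x,z}\,|\E_{h\in H}f(xhz)|^2=o(1),
\end{equation}
then $f$ is $T$-uniform.
\end{proposition}
\begin{proof}
\emph{Case} (a). Write $u^y=\lambda(y)u$. Let $T$ act on $W=\F^2$ by $y(u,u')=(u,\lambda(y)u')$, and let $K=\{(u,-u)\}$. Then (H1) and (H2) hold. For fixed $x$ and $z$, the function
$$(y,(u,u'))\longmapsto f(xuyu'z)=f\big(xy\,(\lambda(y)u+u')\,z\big)$$
is admissible. Substitute $xuy$ for $x$ and $u'z$ for $z$, and apply Proposition~\ref{propCore}. This gives
$$\E_{x,z,t}\prod_jf(xt^{a_j}z)=\E_{x,z,y,t}\prod_j\E_{u\in H}f(xyt^{a_j}uz)+o(1),$$
which is $o(1)$ by \eqref{eqAvg}. Now use Lemma~\ref{lemUni}(i).

\emph{Case} (b). Here $q$ is unbounded. We identify matrices in $\SL_d(q)$ with their images in $H$. Choose at random a nonzero vector $v$ and a nonzero linear form $\varphi$ with $\varphi(v)=0$, and let $\nu$ be the law of the transvection $1+v\otimes\varphi$. By \eqref{eqGluck} and Lemma~\ref{lemComm}, it suffices to prove \eqref{eqConj}, where we may let $t$ range over $\widetilde T$.

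For $L\in W=\mathrm M_d(\F_q)$, put
$$\Theta(L)=1+(Lv)\otimes(\varphi\adj L)\in\SL_d(q).$$
If $e_1,\ldots,e_{d-1}$ is a basis of $\ker\varphi$, then $\varphi\adj L$ is a fixed multiple of $\det(Le_1,\ldots,Le_{d-1},\,\cdot\,)$. As $v\in\ker\varphi$, it follows that \emph{$\Theta(L)$ depends only on the restriction of $L$ to $\ker\varphi$}. If $L$ is invertible, then
$$\Theta(Lt^a)=Lt^a\,\big(1+\det(L)\,v\otimes\varphi\big)\,t^{-a}L^{-1}.$$

The algebra $E=\F_q[\widetilde T]$ is a product of fields, of total dimension $d$. The determinant maps $E^\times$ onto $\F_q^\times$, so we can write $L=L_0e$ with $L_0\in\SL_d(q)$ and $e\in E^\times$. The factor $L_0$ can be absorbed in $x$ and $z$. Scaling $v$ and conjugating by $e$ both preserve $\nu$. Since almost all matrices are invertible, the left side of \eqref{eqConj} equals
\begin{equation}\label{eqTheta}
\E_{x,z,v,\varphi}\;\E_{t\in\widetilde T,\,L\in W}\prod_jf\big(x\,\Theta(Lt^{a_j})\,z\big)+o(1).
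\end{equation}

Let $\widetilde T$ act on $W$ by $y\cdot L=Ly^{-1}$, and let $K$ consist of the matrices that vanish on $\ker\varphi$. Then (H1) holds. Also (H2) holds when $\varphi$ generates the dual space as an $E$-module, which happens with probability $1-o(1)$. The function $(y,L)\mapsto f(x\Theta(Ly)z)$ is admissible. By Proposition~\ref{propCore}, the expression \eqref{eqTheta} equals
$$\E_{x,z,v,\varphi}\,\big(\E_{L}\,f(x\Theta(L)z)\big)^{k+1}+o(1).$$
For fixed $v$ and $\varphi$, the law of $\Theta(L)$ is conjugation-invariant, and it is supported on transvections apart from a mass $o(1)$. By \eqref{eqGluck} we may replace it with the uniform measure on $H$, and \eqref{eqAvg} completes the proof.
\end{proof}

The conjugation trick also takes care of central extensions.

\begin{proposition}\label{propCent}
Let $G$ be $\varepsilon$-quasirandom, of unbounded order, and let $Z=Z(G)$. If every bounded function of mean zero on $G/Z$ is $TZ/Z$-uniform, then every bounded function $f$ of mean zero on $G$ is $T$-uniform.
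\end{proposition}
\begin{proof}
We apply Lemma~\ref{lemComm} with $\nu$ uniform on $G$. For fixed $x,h,z$, the function $\tilde f(y)=f(xyhy^{-1}z)$ is defined on $G/Z$. The left side of \eqref{eqConj} equals
$$\E_{x,h,z}\,\E_{b,b'\in G}\,\E_t\prod_j\tilde f(bt^{a_j}b'),$$
since $b$ can be absorbed in $x$ and $z$, and $b'$ in $h$. By Lemma~\ref{lemUni}(ii) this is $\E_{x,h,z}(\E\tilde f)^{k+1}+o(1)$. Let $f_\chi$ be the isotypic components of $f$. Then
$$\E_{x,h,z}|\E\tilde f|^2=\sum_{\chi\neq1}\|f_\chi\|_2^2\;\E_h\frac{|\chi(h)|^2}{\chi(1)^2}\leq|G|^{-2\varepsilon}\|f\|_2^2=o(1).\qedhere$$
\end{proof}

\section{Mixing in quasirandom groups}\label{secEnd}

From now on $G$ is $\varepsilon$-quasirandom, of unbounded order. We first show that a condition on the simple quotients is enough to give uniformity.

\begin{proposition}\label{propQuot}
Let $T$ be a cyclic subgroup of $G$. Suppose that, in each simple quotient $S$, the image $T_S$ of $T$ has order prime to the characteristic of $S$, and that $S$ has a $T_S$-regular subgroup. Then every bounded function of mean zero on $G$ is $T$-uniform.
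\end{proposition}
\begin{proof}
We use induction on the number of steps in (Q3), noting that the hypothesis passes to quotients. Proposition~\ref{propCent} handles the central steps. In any other step we factor out a non-central minimal normal subgroup $N$. By induction, it is enough to consider a function $f$ whose average on every coset of $N$ is zero. We find a $T$-regular subgroup $H\leqslant N$ that satisfies \eqref{eqAvg}, and then Proposition~\ref{propReg} applies.

If $N$ is a simple direct factor, take the subgroup $H$ given by the hypothesis. The left side of \eqref{eqAvg} is $\langle f*\nu,f\rangle$, where $\nu$ is the law of $h^z$. This is $o(1)$ by \eqref{eqGluck}.

Now let $N$ be an abelian $p$-group, and let $\F=\End_G(N)$. The groups $T_S$ have unbounded order. So, by Lemma~\ref{lemChief}(i), the $p'$-part of the order of $T$ on $N$ is unbounded. By Lemma~\ref{lemChief}(ii), a generator of $T$ has an eigenvalue of unbounded order. A corresponding irreducible $\F[T]$-submodule $H$ of $N$ is $T$-regular of type (a).

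Decompose $f=\sum_{\xi}f_\xi$ under right translation by $N$, where $\xi$ runs over the nonzero $\F$-linear forms on $N$. The left side of \eqref{eqAvg} equals
$$\sum_\xi\|f_\xi\|_2^2\;\Prob_z\big(H^z\subseteq\ker\xi\big),$$
and this is $o(1)$ by Lemma~\ref{lemChief}(iii).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thMain} and~\ref{thAll}]
For each simple quotient $S$, say over $\F_q$, we specify some maximal tori, each with a regular subgroup in the sense of Section~\ref{secUni}.

For Theorem~\ref{thMain} we take all the maximal tori. In $\PSL_d(q)$ we let $H=S$. A maximal torus of $\Sp_{2d}(q)$ is a product of maximal tori of commuting subgroups $\SL_2(q^{m_i})$, with $\sum m_i=d$, and we let $H$ be the image of the first of these subgroups.

For Theorem~\ref{thAll} we take the conjugates of a Cartan subgroup of a Borel subgroup. We let $H\cong\F_q$ be the center of the highest root subgroup. The Cartan subgroup acts on $H$ through a subgroup of bounded index in $\F_q^\times$.

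Let $\cS$ be the set of $g\in G$ whose image in each $S$ lies in one of the chosen tori. A proportion $1-o(1)$ of each torus consists of regular elements, and these lie in no other maximal torus. Together with (Q2), this shows that $|\cS|=(1-o(1))|G|$ in the first case, and $|\cS|\geq c(\varepsilon)|G|$ in the second. It also shows that, for every fixed $R$, almost all $g\in\cS$ have all their root values of order greater than $R$.

Suppose that $\E_{g\in\cS}D(g)\neq o(1)$, and group the elements of $\cS$ by the conjugacy class of the subgroup that they generate. We find a cyclic subgroup $C\subseteq\cS$, on which all the roots have unbounded order, such that
\begin{equation}\label{eqBad}
\E_{c,z}\,D(c^z)\neq o(1),
\end{equation}
where $c$ ranges over the generators of $C$.

There are boundedly many roots. For each of them choose a prime $\ell$ such that the $\ell$-part of its order on $C$ is unbounded. Let $C_\ell$ be the Sylow $\ell$-subgroup of $C$. Let $T$ be generated by $C_\ell$ for the chosen primes that are unbounded, and by the $\ell$-th powers in $C_\ell$ for those that are bounded. The roots still have unbounded order on $T$, so Proposition~\ref{propQuot} applies.

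If $c$ generates $C$, then so does $ct$ for a proportion $1-o(1)$ of the $t\in T$. Hence, for a random generator $c$, the law of $ct$ is within $o(1)$ of the law of $c$. So \eqref{eqBad} gives a generator $c$ with $\E_gD(g)\neq o(1)$, where now $g=(ct)^z$ for random $t$ and $z$.

By Proposition~\ref{propQuot} and Lemma~\ref{lemUni}(ii), this distribution of $g$ satisfies
\begin{equation}\label{eqWeak}
\E_{x,g}\prod_jF_j(xg^j)=\prod_j\E F_j+o(1)
\end{equation}
for all bounded real functions $F_j$. It remains to move the average over $g$ outside the absolute value. By multilinearity we may assume that some $f_l$ has mean zero. Applying \eqref{eqWeak} to the functions $F_j(y)=f_j(y)f_j(ay)$, we get
$$\E_gD(g)^2=\E_{a\in G}\,\E_{x,g}\prod_jf_j(xg^j)f_j(axg^j)\leq\E_a\big|\E_yf_l(y)f_l(ay)\big|+o(1).$$
By Schur orthogonality, the last average is at most $|G|^{-\varepsilon/2}$. This is the desired contradiction.
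\end{proof}

\end{document}
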